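\documentclass[a4paper,10pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,paralist}
\swapnumbers
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{conv}[defn]{Conventions}
\newtheorem{setup}[defn]{Facts}
\newtheorem{con}[defn]{Construction}
\newtheorem{ex}[defn]{Example}
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}
\setdefaultenum{\normalfont (a)}{i.}{A.}{1.}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fz}{\mathfrak{z}}
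\newcommand{\oO}{\mathcal{O}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Rm}{Rm}
\newcommand{\Difforb}{\Diff_{\mathrm{Orb}}}

\title{Finite-Dimensional Subgroups of Orbifold Diffeomorphism Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of Ado's theorem for diffeomorphism groups. Every Lie group with finitely many components, linear or not, is isomorphic to a closed group of diffeomorphisms of a closed manifold, acting freely and real analytically. We also classify the connected Lie groups which act faithfully on a disc, on a sphere of even dimension, or on a rationally acyclic compact orbifold. In each case they are exactly the groups whose radical is linear.
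\end{abstract}

\section*{Introduction and Statement of Results}

The diffeomorphisms of a closed manifold form a regular infinite-dimensional Lie group \cite{milnor}. Schmeding \cite{schmeding} extended this theorem to the diffeomorphism group $\Difforb(Q)$ of a second countable reduced orbifold $Q$ (see \cite{rot} for recent work on these groups). A basic question about such a family of large groups is which finite-dimensional Lie groups it contains. If $Q$ is connected and not compact, the identity component of $\Difforb(Q)$ consists of compactly supported maps, so by Newman's theorem it does not even contain a circle. We therefore consider compact orbifolds.

For Lie algebras the question is settled by Ado's theorem, since $\GL_n(\RR)$ acts faithfully on the sphere $\SSS^n$. However, Ado's theorem fails for groups, and it fails for two reasons. A Levi subgroup may be non-linear, as for the universal covering group of $\SL_n(\RR)$. The radical may be non-linear, as for Birkhoff's \emph{reduced Heisenberg group} \cite{birkhoff}, the quotient of the three-dimensional Heisenberg group by an infinite cyclic central subgroup. Neither defect disappears if matrix algebras are replaced by Banach algebras or by complete algebras with continuous inversion \cite{luminet,beltita}. Our first result shows that both disappear in diffeomorphism groups.

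\paragraph{Theorem A} \emph{Let $G$ be a Lie group with finitely many components. There is a free real analytic action of $G$ on a closed connected manifold $M$ such that $G\to\Diff(M)$ is a topological embedding with closed image. If a Levi subgroup of the identity component of $G$ is linear, the action can be chosen to preserve a volume density.}

\medskip
Locally compact groups of diffeomorphisms of a connected manifold are Lie groups, by Bochner and Montgomery \cite{bochner}. Theorem A is the converse for groups with finitely many components. It is also a smooth, finite-dimensional form of Veech's theorem \cite{veech} that every locally compact group acts freely on some compact space.

The picture changes if the orbifold has to be topologically simple. Then one of the two obstructions to linearity survives and the other does not.

\paragraph{Theorem B} \emph{For a connected Lie group $G$ the following are equivalent:
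\begin{compactenum}
\item The radical of $G$ is linear.
\item $G$ acts smoothly and faithfully on a closed disc.
\item $G$ acts smoothly and faithfully on a sphere of even dimension.
\item There is an injective smooth homomorphism $G\to\Difforb(Q)$ for a compact orbifold $Q$ whose underlying space has the rational cohomology of a point.
\end{compactenum}
In this case $G$ acts smoothly and faithfully on $\DD^n$ and on $\SSS^n$ for all sufficiently large $n$.}

\medskip
In particular, all connected semisimple Lie groups and all simply connected Lie groups act faithfully on spheres. In contrast, the reduced Heisenberg group acts faithfully on no sphere of any dimension (Corollary \ref{cor:heis}).

\medskip
Special cases of these theorems are classical. Linear groups act on spheres and on compact quotients of $\SL_n(\RR)$, the reduced Heisenberg group acts on a nilmanifold, and a semisimple group $KAN$ with finite centre acts on $KAN/AN$. Hirsch \cite{hirsch1,hirsch2} surveys faithful actions of Lie groups on manifolds. The question is a continuous counterpart of the study of finite groups of diffeomorphisms, where finite Heisenberg groups acting on line bundles over tori play a similar role \cite{mundet}. We are not aware of earlier results covering all Lie groups.

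The proofs use several known ideas. For Theorem A, each character of the centre is realized on a circle bundle. The main case uses torus bundles over arithmetic quotients, modelled on Kuga's fibre varieties. The construction in Theorem B uses a compactification of a semisimple group in the spirit of Oshima \cite{oshima}, De Concini and Procesi \cite{dcp}, and Albin, Dimakis, Melrose and Vogan \cite{admv}. Its corners are removed with the flattening map which Tsuboi \cite{tsuboi} and Parkhe \cite{parkhe} used along boundaries. The obstruction in Theorem B combines an invariant measure with a curvature form of the kind appearing in Bott's residue formula \cite{bott}.

We do not optimize dimensions, and our actions on discs and spheres are only of class $C^\infty$. Our obstruction needs a fixed point of a torus, so we leave the following question unanswered.

\medskip\noindent
\textbf{Open Problem:} Can a connected Lie group with non-linear radical act smoothly and faithfully on a sphere of odd dimension?

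\medskip
Section \ref{sect:prelim} lists the results we quote. Theorem A is proved in Section \ref{sect:free}, and Theorem B in Sections \ref{sect:discs} and \ref{sect:obstr}. Section \ref{sect:appl} contains applications. Two technical lemmas on manifolds with corners are proved in the appendices.

\section{Preliminaries and Notation}\label{sect:prelim}

\begin{conv}
Apart from diffeomorphism groups, Lie groups are finite-dimensional. Homomorphisms are continuous. A Lie group is \emph{linear} if it admits an injective homomorphism to some $\GL_n(\RR)$. Levi subgroups carry their intrinsic Lie group structure. We write $Z(G)$ for the centre of $G$, $G'$ for its commutator subgroup and $\TT\subseteq\CC$ for the circle group. Analytic means real analytic.

An \emph{action} of $G$ on a compact reduced orbifold $Q$ is a smooth homomorphism $G\to\Difforb(Q)$, with the Lie group structure of \cite{schmeding}. For a manifold this is a smooth action in the usual sense. For $\xi\in\fg$ let $X_\xi$ be the orbisection (orbifold vector field) whose flow is the action of $\exp(-t\xi)$. Then $X_{[\xi,\eta]}=[X_\xi,X_\eta]$, where the bracket is the usual one in orbifold charts.
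\end{conv}

\begin{setup}[Linear Lie groups]\label{facts:linear}
The following are classical results of Malcev, Harish-Chandra, Goto and Chevalley. See \cite[Chapter XVIII]{hochschild}, \cite[Chapter 16]{hilgert} and \cite{goto}.
\begin{compactenum}
\item A connected Lie group is linear if and only if its radical and a Levi subgroup are linear.
\item A connected solvable Lie group with Lie algebra $\fr$ is non-linear if and only if $\exp(\RR\zeta)$ is relatively compact for some $\zeta\in[\fr,\fr]\setminus\{0\}$.
\item A connected linear semisimple Lie group has finite centre, and its quotients are linear.
\item A connected linear Lie group is isomorphic to a closed subgroup of some $\GL_m(\RR)$.
\item The commutator subgroup of a connected Lie subgroup of $\GL_n(\RR)$ is closed in $\GL_n(\RR)$.
\end{compactenum}
We also use that $[\fg,\fr]=\fr\cap[\fg,\fg]$ acts by nilpotent operators in every finite-dimensional representation of $\fg$, where $\fr$ is the radical. Finally, the centre of a connected Lie group is a product of finitely many copies of $\RR$, $\TT$ and cyclic groups.
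\end{setup}

\begin{setup}[Division algebras]\label{facts:order}
For every odd prime $p$ there is a unital subring $\oO\subseteq M_p(\RR)$ with these properties: $\oO$ is a lattice in the vector space $M_p(\RR)$, $\tr(\oO)\subseteq\ZZ$, every non-zero element of $\oO$ is a non-singular matrix, and $\Gamma:=\oO\cap\SL_p(\RR)$ is a cocompact discrete subgroup of $\SL_p(\RR)$. One takes an order in a central division algebra of degree $p$ over $\QQ$ (see \cite[Section 6.8]{morris}).
\end{setup}

\begin{setup}[Torus actions]\label{facts:borel}
If a torus $T$ acts on a compact orbifold $Q$, then the underlying space and the fixed point set $Q^T$ satisfy
\[
\dim H^*(Q^T;\QQ)\le\dim H^*(Q;\QQ),\qquad \chi(Q^T)=\chi(Q).
\]
This holds for finite $T$-CW complexes \cite[Section 3.1]{allday}. It applies to $Q$, which is the quotient by $\mathrm{O}(n)$ of a compact smooth $T\times\mathrm{O}(n)$-manifold, namely the orthonormal frame bundle of an invariant metric.
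\end{setup}

\section{Free Actions on Closed Manifolds}\label{sect:free}

We begin with the well-known construction for linear groups.

\begin{lem}\label{lem:linear}
Let $m\ge1$ and let $p>m+1$ be prime. Let $\GL_m(\RR)$ act on $\SL_p(\RR)/\Gamma$ through
\[
j(A):=\diag(A,\det A^{-1},1,\dots,1).
\]
This action is free, analytic and volume preserving, and the map $\GL_m(\RR)\to\Diff(\SL_p(\RR)/\Gamma)$ is proper.
\end{lem}

\begin{proof}
If $j(A)$ has a fixed point, it is conjugate to some $\gamma\in\Gamma$. Since $j(A)$ has the eigenvalue $1$, the element $\gamma-1\in\oO$ is singular. Hence $\gamma=1$. In the framing by right invariant vector fields, the derivative of the translation by $g\in\SL_p(\RR)$ is $\Ad(g)$. The remaining claims follow because $\det\Ad(g)=1$ and because $j$ and $\Ad$ are proper.
\end{proof}

As $G/Z(G)$ is linear for connected $G$, the problem lies in the centre. \emph{Until Proposition \ref{prop:real} is proved, $G$ is connected and simply connected, and $C:=Z(G)$.} For $a=(t,r)\in\TT\times\RR$ and $\theta\in\Theta:=\RR/2\pi\ZZ$ put
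\[
a\langle\theta\rangle:=t\,e^{2\pi i r\sin\theta}\in\TT .
\]
The component $t$ will make our actions free, and the component $r$ will make their images closed.

\begin{defn}
A \emph{realization} of a homomorphism $\alpha\colon C\to\TT\times\RR$ is a closed analytic manifold $M$ with commuting analytic actions of $G$ and $\TT$, together with a $G\times\TT$-invariant analytic submersion $\theta\colon M\to\Theta$ with connected fibres, such that $\TT$ acts freely and
\[
z.x=\alpha(z)\langle\theta(x)\rangle.x\qquad\text{for all } z\in C,\ x\in M.
\]
\end{defn}

If $M_1$ and $M_2$ realize $\alpha_1$ and $\alpha_2$, then the quotient of $M_1\times_\Theta M_2$ by $(x_1,x_2)\mapsto(t.x_1,t^{-1}.x_2)$, $t\in\TT$, realizes the product $\alpha_1\alpha_2$. If both $M_i$ carry $G\times\TT$-invariant volume densities, so does this quotient.

\begin{con}\label{con:kuga}
Let $J_m$ be the group of real block matrices
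\[
\begin{pmatrix}1&b&c\\0&A&a\\0&0&1\end{pmatrix},\qquad A\in\GL_m(\RR),
\]
where $a$ is a column and $b$ a row. Let $p>m+1$ be an odd prime, and let $H_p$ be the group $\SL_p(\RR)\times M_p(\RR)\times M_p(\RR)\times\RR$ with product
\[
(A,a,b,c)(A',a',b',c')=\bigl(AA',\ a+Aa',\ bA'+b',\ c+c'+\tr(ba')\bigr).
\]
We embed $J_m$ in $H_p$ as follows: replace $A$ by $j(A)$, extend $a$ and $b$ by zeros to $p\times p$-matrices concentrated in the first column and the first row respectively, and keep $c$.

By \ref{facts:order}, $\Lambda:=\Gamma\times\oO\times\oO\times\ZZ$ is a discrete subgroup of $H_p$. It is cocompact, because it projects onto $\Gamma$ and meets the normal subgroup $\{A=1\}$ in a cocompact subgroup. The central elements $(1,0,0,c)$ induce a free action of $\RR/\ZZ\cong\TT$ on the closed connected manifold $H_p/\Lambda$. Since $H_p$ has a lattice, it is unimodular, so $H_p/\Lambda$ has an invariant volume. Finally, $\delta_s(A,a,b,c):=(A,sa,b,sc)$ is an endomorphism of $H_p$ for each $s\in\RR$.
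\end{con}

Call a continuous function $f\colon G\to\RR$ \emph{admissible} if its right translates $R_hf\colon g\mapsto f(gh)$ span a finite-dimensional space and
\[
f(gz)=f(g)+f(z)\qquad\text{for all } g\in G,\ z\in C .
\]

\begin{lem}\label{lem:admissible}
If $f$ is admissible, then $z\mapsto(e^{2\pi if(z)},0)$ and $z\mapsto(1,f(z))$ have realizations with invariant volume.
\end{lem}

\begin{proof}
If $f|_C=0$, take $\Theta\times\TT$ with the trivial action of $G$. Otherwise let $E$ be the span of the right translates of $f$. It contains the constant function $\mathbf 1$, since $R_zf-f=f(z)\mathbf 1$. For $v=\sum c_iR_{h_i}f$ and $z\in C$ we have
\[
R_zv-v=f(z)\Bigl(\sum c_i\Bigr)\mathbf 1 .
\]
Hence $\varepsilon(v):=\sum c_i$ is a well-defined $G$-invariant functional on $E$, with $\varepsilon(f)=1$ and $\varepsilon(\mathbf 1)=0$. Choose a basis $\mathbf 1,v_1,\dots,v_m$ of $\ker\varepsilon$ and append $f$. In this basis, right translation is a homomorphism $\kappa\colon G\to J_m\subseteq H_p$, and $\kappa(z)=(1,0,0,f(z))$ for $z\in C$.

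The two realizations are given by $H_p/\Lambda\times\Theta$ with the actions
\[
g.(x,\theta)=(\kappa(g)x,\theta)\qquad\text{and}\qquad g.(x,\theta)=(\delta_{\sin\theta}(\kappa(g))x,\theta).\qedhere
\]
\end{proof}

Write $G=R\rtimes S$, with $R$ the radical and $S$ simply connected and semisimple. Let $\sigma\colon G\to S$ be the projection, and put $\fc:=\fz(\fg)\cap[\fg,\fg]\subseteq[\fg,\fr]$.

\begin{lem}\label{lem:exist}
For each linear functional $\lambda$ on $\fc$ there is an admissible $f$ with $f(\exp\xi)=\lambda(\xi)$ for $\xi\in\fc$ and $f|_{C\cap S}=0$.
\end{lem}

\begin{proof}
By Ado's theorem there is a representation $\rho\colon G\to\GL_n(\CC)$ with injective differential. By Mostow's theorem \cite{mostow}, the Zariski closure of $\rho(G)$ is a semidirect product $\mathbf G=\mathbf L\ltimes\mathbf U$, where $\mathbf U$ is the unipotent radical, and every semisimple element of $\mathbf G$ is conjugate into $\mathbf L$.

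If $w\in Z(\mathbf G)$, its Jordan components $w_s$ and $w_u$ are central. Therefore $w_s\in\mathbf L$ and $w_u\in\mathbf U$. For $\xi\in\fc$, the elements $\rho(\exp t\xi)$ are central and unipotent, so $d\rho$ embeds $\fc$ in the Lie algebra of $\mathbf U$. Choose a real linear functional $\wt\lambda$ on that Lie algebra with $\wt\lambda\circ d\rho=\lambda$ on $\fc$, and define
\[
\Phi(lu):=\wt\lambda(\log u)\qquad (l\in\mathbf L,\ u\in\mathbf U).
\]
This is the real part of a regular function on $\mathbf G$, so its translates span a finite-dimensional space. For central $w$ we have $luw=(lw_s)(uw_u)$ and $\log(uw_u)=\log u+\log w_u$. Thus $\Phi(luw)=\Phi(lu)+\Phi(w)$.

Since $\rho(C)\subseteq Z(\mathbf G)$, the function $f:=\Phi\circ\rho$ is admissible, and $f(\exp\xi)=\lambda(\xi)$ on $\fc$. For $z\in C\cap S$, the element $\rho(z)$ has finite order by \ref{facts:linear}(c). It is therefore semisimple, and $f(z)=0$.
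\end{proof}

\begin{prop}\label{prop:real}
Every homomorphism $\alpha\colon C\to\TT\times\RR$ has a realization. If $\alpha$ is trivial on a subgroup $Z_0\subseteq C\cap S$ for which $S/Z_0$ is linear, it has a realization with invariant volume.
\end{prop}

\begin{proof}
We write $\alpha$ as a product of three realizable homomorphisms.

\emph{Step 1.} There are linear functionals $\lambda_1,\lambda_2$ with $\alpha(\exp\xi)=(e^{2\pi i\lambda_1(\xi)},\lambda_2(\xi))$ for $\xi\in\fc$. Lemmas \ref{lem:admissible} and \ref{lem:exist} give a homomorphism $\alpha_1$, realizable with invariant volume, which agrees with $\alpha$ on $\exp\fc$ and is trivial on $C\cap S$.

\emph{Step 2.} As $\TT\times\RR$ is divisible, $\alpha|_{C\cap S}$ extends to a homomorphism $\psi$ on the discrete group $Z(S)$. Put $\alpha_2:=\psi\circ\sigma|_C$. It agrees with $\alpha$ on $C\cap S$ and is trivial on $\exp\fc$. Let $S=KAN$ be an Iwasawa decomposition and $Y:=S/AN$. Then $Z(S)$ acts freely, properly and cocompactly on $Y\cong K$. The quotient of $Y\times\Theta\times\TT$ by the relations
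\[
(zy,\theta,t)\sim(y,\theta,\psi(z)\langle\theta\rangle\,t),\qquad z\in Z(S),
\]
realizes $\alpha_2$, where $G$ acts on $Y$ through $\sigma$.

Under the additional hypothesis we take for $Y$ a closed connected manifold on which $S/Z_0$ acts freely and preserves a volume (Lemma \ref{lem:linear}). Then $\psi$ factors through the finite group $Z(S)/Z_0$, which acts freely on $Y$. The same formula now gives a realization with invariant volume.

\emph{Step 3.} We claim that $C\cap G'=\exp(\fc)\,(C\cap S)$. An element of $G'$ has the form $z=\exp(\xi)s$ with $\xi\in[\fg,\fr]$ and $s\in S$. If $z$ is central, then $s\in Z(S)$, so $\Ad_\fg(s)$ has finite order by \ref{facts:linear}(c). Its inverse $e^{\ad\xi}$ is unipotent, so both are trivial. Since $\ad\xi$ is nilpotent, this gives $\xi\in\fc$, and the claim follows.

Hence $\alpha_3:=\alpha\alpha_1^{-1}\alpha_2^{-1}$ is trivial on $C\cap G'$. The subgroup $CG'=\Ad^{-1}(\Ad(G)')$ is closed by \ref{facts:linear}(e). So $C/(C\cap G')$ is isomorphic to a closed subgroup of the vector group $G/G'$, and $\alpha_3$ extends to a homomorphism $\varphi\colon G\to\TT\times\RR$. The action $g.(\theta,t)=(\theta,\varphi(g)\langle\theta\rangle\,t)$ on $\Theta\times\TT$ realizes $\alpha_3$ and preserves volume.
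\end{proof}

\begin{proof}[Proof of Theorem A]
First let $G$ be connected, with centre $Z$. By \ref{facts:linear}(d) and Lemma \ref{lem:linear}, the linear group $G/Z$ acts freely and analytically on a closed connected manifold $M_0$, preserving a volume, and $G/Z\to\Diff(M_0)$ is proper.

Choose characters $\chi_1,\dots,\chi_k\colon Z\to\TT$ which separate points. Also choose homomorphisms $\lambda_1,\dots,\lambda_l\colon Z\to\RR$ which together form a proper map to $\RR^l$. Write $G=\wt G/D$ with $\wt G$ simply connected, so that $Z=Z(\wt G)/D$. By Proposition \ref{prop:real}, the pullbacks of $(\chi_i,0)$ and $(1,\lambda_j)$ to $Z(\wt G)$ have realizations $M_i$ and $N_j$. The group $D$ acts trivially on these, so they are $G$-manifolds. Put
\[
M:=M_0\times M_1\times\dots\times M_k\times N_1\times\dots\times N_l .
\]
If $g\in G$ has a fixed point in $M$, the factor $M_0$ shows $g\in Z$, and the factors $M_i$ show $\chi_i(g)=1$ for all $i$. Thus the action is free.

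Suppose the diffeomorphisms defined by $g_n\in G$ converge. The factor $M_0$ shows that, along a subsequence, $g_n=h_nz_n$ with $(h_n)$ convergent and $z_n\in Z$. Then the diffeomorphisms defined by the $z_n$ converge as well. We claim that each sequence $\lambda_j(z_n)$ is bounded. Otherwise, along a further subsequence, we find points $x_n\to x$ in $N_j$ with $\theta(x)=0$ and $\lambda_j(z_n)\sin\theta(x_n)=\frac12$. Then $z_n.x=x$, whereas $z_n.x_n\to(-1).x\ne x$. This contradicts uniform convergence. So $(z_n)$ has a convergent subsequence. Hence $G\to\Diff(M)$ is proper and injective, which makes it a closed embedding.

If a Levi subgroup of $G$ is linear, apply the second part of Proposition \ref{prop:real} with $Z_0=D\cap S$, where $S$ is the corresponding Levi subgroup of $\wt G$. Then all factors of $M$ have invariant volumes.

Finally, let $G$ have finitely many components, and let $M$ be constructed for the identity component $G_0$. The maps $u\colon G\to M$ with $u(hg)=h.u(g)$ for $h\in G_0$ form a manifold $M^{[G:G_0]}$, on which $G$ acts analytically by right translation. Evaluation at $1$ is $G_0$-equivariant. So $G_0$ acts freely, and the map from $G$ to the diffeomorphism group is proper. Take the product with a group $\SO(q)$ containing $G/G_0$, on which $G$ acts by left translations. The resulting action is free. Both steps preserve the existence of an invariant volume density.
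\end{proof}

\section{Actions on Discs and Spheres}\label{sect:discs}

\begin{defn}
A \emph{manifold with faces} is a manifold with corners $W$ together with closed subsets $F_1,\dots,F_m$ covering $\partial W$, with the following property. Every point has an \emph{adapted chart} into some $[0,\infty[^k\times\RR^{n-k}$, in which the $F_i$ meeting the chart correspond bijectively to the $k$ boundary hyperplanes. Actions on $W$ are required to preserve each $F_i$.
\end{defn}

The next two lemmas are proved in Appendices \ref{app:round} and \ref{app:compact}.

\begin{lem}\label{lem:round}
Let $G$ act smoothly on a compact manifold with faces $W$.
\begin{compactenum}
\item The space $W$ has a structure of a smooth manifold with boundary for which the action is smooth.
\item If $W$ has no corners, $G$ acts smoothly on the double of $W$, commuting with the reflection. The action on each half is topologically conjugate to the given one.
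\end{compactenum}
\end{lem}

\begin{lem}\label{lem:compact}
Let $S$ be a connected semisimple Lie group with trivial centre, and let $K$ be a maximal compact subgroup. There is a compact manifold with faces $P$, with interior $S$, to which the left and right actions of $S$ extend smoothly, and on which the right action of $K$ is free.
\end{lem}

\begin{prop}\label{prop:contractible}
Let $G$ be a connected Lie group whose radical $R$ is linear. Then $G$ acts smoothly and faithfully on a compact contractible manifold with faces.
\end{prop}

\begin{proof}
Let $\wt S$ be the simply connected group of a Levi subalgebra $\fs$, and put $S:=\wt S/Z(\wt S)$. Let $K$ and $P$ be as in Lemma \ref{lem:compact}. The preimage $\wt K$ of $K$ in $\wt S$ is connected and contains $Z(\wt S)$. We have $G=H/D$, where $H:=R\rtimes\wt S$ and $D$ is a discrete central subgroup with $D\cap R=\{1\}$. So the projection $\sigma\colon H\to\wt S$ maps $D$ injectively into $Z(\wt S)$.

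\emph{Step 1: an auxiliary linear group.} The action of $\wt S$ on $R$ factors through the linear group $S_1:=\Ad_\fg(\wt S)$. Put $H_1:=R\rtimes S_1$, and let $\rho\colon H\to H_1$ be the quotient map. The map $(\rho,\sigma)\colon H\to H_1\times\wt S$ is injective. Its restriction to $D$ has a discrete central subgroup $D_1\subseteq H_1\times\wt K$ as its image. We claim that the connected Lie group
\[
L:=(H_1\times\wt K)/D_1
\]
is linear.

A Levi subgroup of $L$ has Lie algebra $\fs\oplus[\fk,\fk]$. It is a quotient of the product of $S_1$ with a compact semisimple group, so it is linear by \ref{facts:linear}(c). The radical of $L$ has Lie algebra $\fr\oplus\fz(\fk)$, whose derived algebra is $[\fr,\fr]$. Since $\sigma|_D$ is injective, $H_1$ is mapped isomorphically onto the kernel of $L\to\wt K/\sigma(D)$. Hence $R$ is a closed subgroup of $L$. By \ref{facts:linear}(b), applied first to $R$ and then to the radical of $L$, this radical is linear. Now \ref{facts:linear}(a) proves the claim.

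Let $V$ be a faithful real representation of $L$. Then $L$ acts smoothly and faithfully on the closed disc
\[
B:=\{(v,t)\in V\oplus\RR: t\ge0,\ (v,t)\neq0\}/\RR_{>0}.
\]
So $H_1$ and $\wt K$ have commuting actions on $B$, and a pair acts trivially if and only if it lies in $D_1$.

\emph{Step 2: twisting.} The inclusion $S\subseteq P$ is a homotopy equivalence. Therefore the universal covering $\wt P$ has interior $\wt S$, and the left and right actions of $\wt S$ extend smoothly to $\wt P$. On $Z(\wt S)$ the two actions agree and give the deck transformations. Thus $\wt P\to P/K$ is a principal $\wt K$-bundle. Its base is a compact manifold with faces. It is contractible, because its interior $S/K$ is a Euclidean space. Hence
\[
W:=\wt P\times_{\wt K}B,\qquad [xk,b]=[x,k.b],
\]
is a compact contractible manifold with faces. Let $H$ act on it by $h.[x,b]:=[\sigma(h)x,\rho(h).b]$.

For $d\in D$ we obtain
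\[
d.[x,b]=[x\sigma(d),\rho(d).b]=[x,(\rho(d),\sigma(d)).b]=[x,b].
\]
Conversely, suppose $h$ fixes all points $[1,b]$. Then $\sigma(h)\in\wt K$, and $(\rho(h),\sigma(h))$ acts trivially on $B$. This pair therefore lies in $D_1$, so $h\in D$. The kernel of the action is exactly $D$, and $G$ acts faithfully.
\end{proof}

\begin{prop}\label{prop:spheres}
Suppose $G$ acts smoothly and faithfully on a compact contractible manifold with faces $W$. Then for each $n\ge\dim W+6$ it acts smoothly and faithfully on $\DD^n$, on $\SSS^n$, and on a compact orbifold with underlying space $\DD^n$.
\end{prop}

\begin{proof}
Let $k:=n-\dim W$, and let $G$ act trivially on $\DD^k$. By Lemma \ref{lem:round}(a), $W\times\DD^k$ becomes a compact contractible smooth $G$-manifold with boundary. This boundary is $\partial W\times\DD^k\cup W\times\SSS^{k-1}$. It is homotopy equivalent to the join $\partial W*\SSS^{k-1}$ and so is simply connected. By the $h$-cobordism theorem \cite[\S9, Proposition A]{hcob}, the manifold is diffeomorphic to $\DD^n$.

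Lemma \ref{lem:round}(b) gives a faithful action on the double $\SSS^n$. It commutes with the reflection, and so descends to a faithful action on the quotient orbifold.
\end{proof}

These two propositions prove the implications (a)$\Rightarrow$(b), (b)$\Rightarrow$(c) and (b)$\Rightarrow$(d) of Theorem B, as well as its last sentence.

\section{An Obstruction for Non-Linear Radicals}\label{sect:obstr}

\begin{prop}\label{prop:obstr}
Let a connected solvable Lie group $R$ act faithfully on a compact connected orbifold $Q$. Let $\zeta\in[\fr,\fr]\setminus\{0\}$, and suppose that the closure $T$ of $\exp(\RR\zeta)$ is compact. Then every component $F$ of $Q^T$ satisfies $H^2(F;\RR)\neq0$. If $Q$ is a manifold, then $F$ is not a $2$-sphere.
\end{prop}

\begin{proof}
The operator $\ad\zeta$ is nilpotent and $e^{t\ad\zeta}$ is bounded in $t$. So $\zeta$ is central, and $R$ preserves $F$. Choose a $T$-invariant Riemannian orbifold metric, with Levi-Civita connection $\nabla$ and curvature $\Rm(u,v)=[\nabla_u,\nabla_v]-\nabla_{[u,v]}$. Then $Z:=X_\zeta$ is a non-zero Killing field.

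In each orbifold chart, the preimage of $Q^T$ is the zero set of $Z$, which is a submanifold invariant under the chart group. Thus $F$ is a compact, possibly non-reduced orbifold. Its differential forms compute $H^*(F;\RR)$, as in \cite{satake}. All fields $X_\xi$ are tangent to $F$. The following computations take place in charts and are invariant under changes of charts.

\emph{Step 1: a curvature identity.} For a vector field $X$ let $A_X$ be the endomorphism $v\mapsto\nabla_vX$. Differentiate $[X,Y]=A_YX-A_XY$, and use $(\nabla_vA_Y)X=(\nabla_XA_Y)v+\Rm(v,X)Y$ and the first Bianchi identity. This gives
\begin{equation}\label{eq:bracket}
A_{[X,Y]}=\nabla_XA_Y-\nabla_YA_X-[A_X,A_Y]-\Rm(X,Y).
\end{equation}
Let $A$ be the restriction of $A_Z$ to $TQ|_F$. It has three properties.
\begin{compactitem}
\item It is parallel, by the identity $\nabla_vA_Z=\Rm(v,Z)$ for Killing fields.
\item It is skew-symmetric and nowhere zero, since a Killing field on a connected orbifold is determined by its $1$-jet at a point. Hence $\tr(A^2)<0$.
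\item It commutes with $A_X$ for each $X=X_\xi$. Indeed, the flow of $Z$ preserves $X$ and $\nabla$, and its derivative at a point of $F$ is $e^{tA}$.
\end{compactitem}
On $F$ define functions and a $2$-form by
\[
\mu_X:=\tr(A\,A_X),\qquad \Omega(u,v):=\tr(A\Rm(u,v)).
\]
The form $\Omega$ is closed, by the second Bianchi identity and because $A$ is parallel. For $X=X_\xi$ and $Y=X_\eta$ we have $\tr(A[A_X,A_Y])=0$. So \eqref{eq:bracket} yields
\begin{equation}\label{eq:moment}
\mu_{[X,Y]}=X\mu_Y-Y\mu_X-\Omega(X,Y).
\end{equation}

\emph{Step 2: integration.} Write $Z=\sum_i[X_i,Y_i]$ with fields $X_i,Y_i$ of the action. Since $R$ is solvable, each non-empty closed invariant subset of $F$ carries an $R$-invariant probability measure $\nu$. Invariance implies $\int X_\xi\varphi\,d\nu=0$ for smooth $\varphi$. Hence \eqref{eq:moment} gives
\begin{equation}\label{eq:positive}
\sum_i\int_F\Omega(X_i,Y_i)\,d\nu=-\int_F\tr(A^2)\,d\nu>0 .
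\end{equation}
If $\Omega=d\beta$, then $\Omega(X,Y)=X\beta(Y)-Y\beta(X)-\beta([X,Y])$. The left side of \eqref{eq:positive} is then $-\int\beta(Z)\,d\nu$, which is zero because $Z$ vanishes on $F$. Thus $\Omega$ is not exact.

Suppose finally that $Q$ is a manifold and $F$ is a $2$-sphere. Homogeneous spaces of connected solvable Lie groups are aspherical, so $R$ is not transitive on $F$. The union of the orbits of dimension at most $1$ is therefore non-empty. It is also closed and invariant, and we choose $\nu$ supported on it. There $X_i$ and $Y_i$ are linearly dependent, which contradicts \eqref{eq:positive}.
\end{proof}

\begin{proof}[End of the proof of Theorem B]
Assume (c) or (d), and suppose that the radical $R$ is not linear. By \ref{facts:linear}(b) there are $\zeta$ and $T$ as in Proposition \ref{prop:obstr}.

In case (d), \ref{facts:borel} shows that $Q^T$ is non-empty and has the rational cohomology of a point. This contradicts the proposition.

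In case (c), the fixed point set has Euler characteristic $2$ and total Betti number at most $2$. Let $F$ be a component. It is a closed manifold, and it is orientable because its normal bundle has a complex structure. Since $H^2(F;\RR)\neq0$, the bound on the Betti numbers forces $\dim F=2$ and $H^1(F;\RR)=0$. So $F$ is a $2$-sphere, which the proposition excludes.
\end{proof}

\begin{cor}\label{cor:heis}
The reduced Heisenberg group has no faithful smooth action on any sphere.
\end{cor}

\begin{proof}
By Theorem B it suffices to consider $\SSS^{2k+1}$. A faithful action gives vector fields $X$, $Y$ and $Z=[X,Y]$, where $Z$ generates the central circle $T$. A component of the fixed point set of $T$ would be closed, orientable and of odd dimension, with total Betti number at most $2$. Its second cohomology would vanish, contrary to Proposition \ref{prop:obstr}. So $Z$ has no zeros.

By the Gysin sequence, the compact polyhedron $\SSS^{2k+1}/T$ has Euler characteristic $k+1$. By the Lefschetz theorem, the flow induced on it by $X$ has a stationary point. Thus the compact set $\Sigma:=\{x: X(x)\in\RR Z(x)\}$ is non-empty. On $\Sigma$ we have $X=\varphi Z$ for a continuous function $\varphi$. The time-$t$ map of $Y$ preserves $Z$ and carries $X$ to $X+tZ$. Hence it preserves $\Sigma$ and shifts $\varphi$ by $-t$. So $\varphi$ is unbounded, a contradiction.
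\end{proof}

\section{Application to Foliations and Discrete Groups}\label{sect:appl}

\begin{cor}
Let $N$ be a connected homogeneous Riemannian manifold. There is a closed Riemannian manifold with a smooth foliation all of whose leaves are isometric to $N$.
\end{cor}

\begin{proof}
Write $N=K\backslash G$, where $G$ is connected and acts by isometries from the right, and $K$ is compact. Let $G$ act freely on $M$ as in Theorem A. The orbits descend to a foliation of the closed manifold $K\backslash M$. The leaf through $Kx$ is parametrized bijectively by $Kg\mapsto Kg.x$. Replacing $x$ by $h.x$ changes this parametrization by an isometry of $N$. We thus obtain a smooth metric along the leaves, and we extend it to $K\backslash M$.
\end{proof}

Theorems A and B also apply to all subgroups of the Lie groups in question. Many finitely generated subgroups of non-linear Lie groups are themselves non-linear. See \cite[Section 11]{fisher} for questions on actions of non-linear groups.

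\begin{ex}
\begin{compactenum}
\item Abels' group consists of the upper triangular $4\times4$-matrices over $\ZZ[\frac12]$ with diagonal $(1,2^a,2^b,1)$, $a,b\in\ZZ$. Its quotient by the central subgroup $\ZZ$ in the upper right corner is finitely presented, solvable and not Hopfian \cite{abels}. This quotient lies in the corresponding quotient of a connected solvable Lie group. By Theorem A it acts freely and analytically on a closed manifold, preserving a volume.
\item For $n\ge2$, the preimage of $\Sp_{2n}(\ZZ)$ in the universal covering group of $\Sp_{2n}(\RR)$ is not residually finite \cite{deligne}. By Theorem B it acts smoothly and faithfully on all discs and spheres of large dimension.
\end{compactenum}
\end{ex}

\appendix
\section{Rounding the Corners of a Group Action}\label{app:round}

\begin{proof}[Proof of Lemma \ref{lem:round}]
(a) By induction it suffices to find a smooth structure on $W$ with faces $F_1\cup F_2,F_3,\dots,F_m$ for which the action is smooth. We call a function \emph{flat} along a set if it vanishes there together with all its derivatives.

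\emph{Step 1: flattening} (cf.\ \cite{tsuboi,parkhe}). Put $\epsilon(\tau):=\exp(-\exp(1/\tau))$ for $\tau>0$, and $\epsilon(0):=0$. This function is smooth, flat at $0$, and has positive derivative for $\tau>0$. In each small adapted chart meeting $F_i$, where $i\in\{1,2\}$, replace the coordinate $x_i$ defining $F_i$ by $\tau_i$, where $x_i=\epsilon(\tau_i)$. Denote the other coordinates by $y$.

Consider a change of charts, or a local expression of the action with parameter $g\in G$. Near $F_i$, in the old coordinates, it has the form $x_i'=u_ix_i$ and $y'=Y$. Here $u_i>0$ and $Y$ are smooth functions of $(g,x,y)$. In the new coordinates,
\begin{equation}\label{eq:flat}
\tau_i'=\frac{\tau_i}{1+\tau_i\log\bigl(1-e^{-1/\tau_i}\log u_i\bigr)} .
\end{equation}
So the map is again smooth, and $\tau_i'-\tau_i$ is flat along $\tau_i=0$. In charts meeting both faces, $Y(g,\epsilon(\tau_1),\epsilon(\tau_2),y)-Y(g,0,0,y)$ is flat along $\tau_1=\tau_2=0$.

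\emph{Step 2: straightening.} In the charts meeting both faces, replace $\tau:=\tau_1+i\tau_2$ by $w:=\tau^2$. This is a homeomorphism from the closed quadrant to the closed upper half plane, and a diffeomorphism away from $0$. The union $F_1\cup F_2$ becomes $\{\operatorname{Im}w=0\}$.

By Step 1, the functions $w'-w=(\tau'-\tau)(\tau'+\tau)$ and $y'-Y(g,0,0,y)$ are smooth in $(g,\tau,y)$ and flat along $\tau=0$. Any such function is smooth in $(g,w,y)$. Indeed, the derivatives of order $r$ of $w\mapsto\sqrt w$ are $O(|w|^{1/2-r})$. So all derivatives of the composite tend to $0$ locally uniformly as $w\to0$. Hence the new charts are smoothly compatible, and the action is smooth in them.

(b) This is the argument of \cite{parkhe}, with parameters. Choose a collar of $\partial W$ with normal coordinate $x$. Conjugate the action by a homeomorphism which only changes $x$, is given by $\epsilon$ near the boundary, and is a diffeomorphism on the interior. By \eqref{eq:flat}, the new action differs from $(g,\tau,y)\mapsto(\tau,g.y)$, $y\in\partial W$, by terms which are flat along $\tau=0$. Its extension to the double by reflection is therefore smooth.
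\end{proof}

\section{A Compactification of a Semisimple Group}\label{app:compact}

\begin{proof}[Proof of Lemma \ref{lem:compact}]
Using the adjoint representation and a $K$-invariant inner product, we may assume $S\subseteq\SL_n(\RR)$ and $K\subseteq\SO(n)$. Then $S$ is the identity component of $\mathbf S(\RR)$, where $\mathbf S$ is the Zariski closure of $S$.

\emph{Step 1: construction of $P$.} Let $\mathbf Y$ be the closure of $\mathbf S$ under the embedding
\[
\mathbf S\to\mathbb P(\CC\oplus\End\CC^n)\times\prod_{j=1}^{n-1}\mathbb P(\End\Lambda^j\CC^n),\qquad g\mapsto\bigl([1:g],([\Lambda^jg])_j\bigr).
\]
This is a projective $\mathbf S\times\mathbf S$-variety over $\RR$, which contains $\mathbf S$ as a dense open subset. Apply functorial resolution of singularities and principalization, which are equivariant for algebraic group actions \cite[Chapter 3]{kollar}. We obtain a smooth projective $\mathbf S\times\mathbf S$-variety $\mathbf X$ over $\RR$ and an equivariant morphism $\mathbf X\to\mathbf Y$ which is an isomorphism over $\mathbf S$. Moreover, $\mathbf X\setminus\mathbf S$ is a simple normal crossing divisor whose components $\mathbf D_1,\dots,\mathbf D_m$ over $\RR$ are smooth.

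The sets $\mathbf D_i(\RR)$ are closed hypersurfaces in general position in the closed manifold $\mathbf X(\RR)$. Cut $\mathbf X(\RR)$ open along them. The result is a compact manifold with faces whose interior is $\mathbf S(\RR)$, and the action of $S\times S$ lifts smoothly to it. Let $P$ be the component with interior $S$.

\emph{Step 2: freeness.} For $g\in S$ put $u_j(g):=\Lambda^jg/\|\Lambda^jg\|$, with the operator norm. The projective class of $u_j$ extends continuously to $P$ by construction. Each point of $P$ has arbitrarily small neighbourhoods which meet $S$ in a connected set. So $u_j$ itself extends continuously, and $u_j(xk)=u_j(x)\Lambda^jk$ for $x\in P$ and $k\in K$.

Let $x=\lim g_i$ with $g_i\in S$. Write $g_i=a_id_ib_i$, with $a_i,b_i\in\SO(n)$ and $d_i$ diagonal with non-increasing positive entries. Along a subsequence, $a_i\to a$ and $b_i\to b$. Put $\omega_j:=e_1\wedge\dots\wedge e_j$. The transpose of $u_j(g_i)$ maps $\Lambda^j(a_i)\omega_j$ to $\Lambda^j(b_i^{-1})\omega_j$. In the limit, $\Lambda^j(b^{-1})\omega_j$ lies in the image of $u_j(x)^{\mathsf T}$.

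If $xk=x$, then $\Lambda^j(k^{-1})$ fixes this image pointwise. So $bk^{-1}b^{-1}\in\SO(n)$ fixes $\omega_1,\dots,\omega_{n-1}$, which forces $k=1$.
\end{proof}

\end{document}
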